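\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\KK{\mathbb K}
\def\GL{\mathrm{GL}}\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\IC{\mathrm{IC}}
\def\GG{\mathbf G}\def\bS{\mathbf S}\def\ii{\mathbf i}
\def\Ee{\mathcal E}\def\Ss{\mathcal S}\def\Bb{\mathcal B}\def\Oo{\mathcal O}
\def\mm{\mathfrak m}\def\nn{\mathfrak n}\def\pp{\mathfrak p}
\def\s{\sigma}\def\e{\varepsilon}\def\t{\theta}

\title[Representations distinguished by a unitary group]{Irreducible representations of $\GL_n(F)$ distinguished by a unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

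\begin{document}

\begin{abstract}
Let $F/F_0$ be a quadratic extension of $p$-adic fields. A conjecture of Jacquet, refined by Feigon, Lapid and Offen, predicts that every Galois invariant irreducible complex representation of $\GL_n(F)$ is distinguished by a unitary group. We disprove it for all $n\geq10$, and show that it fails for almost all members of a natural family. This comes from a formula for the multiplicity of unitary periods of an arbitrary irreducible representation, in terms of perverse sheaves on the variety of Langlands parameters. The formula also yields a microlocal sufficient condition for distinction. In particular, the conjecture holds whenever the conormal bundle of the parameter has an open orbit. Finally, for coefficients of characteristic $2$, we prove that the obstruction disappears, and we classify all irreducible representations distinguished by $\GL_n(F_0)$.
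\end{abstract}

\maketitle

\noindent 2020 Mathematics Subject Classification: 22E50, 11F70, 20C08

\noindent Keywords and Phrases: Distinguished representation, Galois involution, Unitary period, Quiver Hecke algebra, Microlocalization

\section{Introduction}

\subsection{}
Let $F/F_0$ be a quadratic extension of $p$-adic fields, with Galois involution $\s$. The group $G=\GL_n(F)$ is the group of $F$-points of $\GL_n$, and also of any unitary group in $n$ variables relative to $F/F_0$. Thus $\GL_n(F_0)$ and the unitary groups are fixed points of Galois involutions of $G$. If $H$ is one of these subgroups, a smooth representation $\pi$ of $G$ is \emph{distinguished} by $H$ when $\Hom_H(\pi,1)\neq0$. The basic problem is to decide which irreducible representations are distinguished. Representations are complex until Paragraph \ref{intro2}.

\subsection{}
Over a finite field, Gow \cite{Gow} solved this problem in both cases. An irreducible representation $\pi$ is distinguished by the general linear subgroup if and only if it is \emph{$\s$-selfdual}, that is $\pi^\s\simeq\pi^\vee$. It is distinguished by the unitary subgroup if and only if it is \emph{$\s$-invariant}, that is $\pi^\s\simeq\pi$.

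Over a $p$-adic field, the first of these statements is false. For supercuspidal representations the defect is a sign, which S\'echerre \cite{Se} computed in terms of types when $p\neq2$, for complex and modular coefficients. For general irreducible representations it is more serious \cite{GMM}.

\subsection{}
The second statement has been expected to survive. \emph{Jacquet's conjecture} asserts that an irreducible representation of $G$ is distinguished by some unitary group if and only if it is $\s$-invariant. It originates in \cite{Ja}, and \cite[Conjecture 6.12]{FLO} is a refined form which specifies the unitary groups. Set
\[ m(\pi)=\sum_h\dim\Hom_{\mathrm U(h)}(\pi,1), \]
where $h$ ranges over the two classes of non-degenerate Hermitian forms of rank $n$. The following is known.
\begin{itemize}
\item Feigon, Lapid and Offen \cite{FLO} proved that $\s$-invariance is necessary, and that it is sufficient for generic, unitarizable and ladder representations.
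\item Beuzart-Plessis \cite{BP}, completing \cite{FLO}, computed $m(\pi)$ for all generic $\pi$.
\item Zou \cite{Zou} treated supercuspidal representations, including modular ones, by the method of \cite{Se} when $p\neq2$.
\end{itemize}
In this article we give a formula for $m(\pi)$ valid for \emph{all} irreducible $\pi$. We deduce that the conjecture is false, and we find a general geometric condition under which it is true.

\subsection{}
The problem reduces to representations whose cuspidal support lies in $\{\rho\nu^i\mid i\in\ZZ\}$, where $\rho$ is a $\s$-invariant cuspidal representation and $\nu=|\det|_F$ (Proposition \ref{line}). These are the Langlands quotients $L(\mm)$, where $\mm$ is a multisegment, that is, a finite formal sum of intervals $[a,b]$ of $\ZZ$. They are all $\s$-invariant.

Write $[a,b]\prec[a',b']$ if $a<a'\leq b+1$ and $b<b'$. Say that $\mm$ is \emph{regular} if its segments have pairwise distinct beginnings and pairwise distinct ends. In that case, let $\Gamma(\mm)$ be the graph whose vertices are the segments of $\mm$, with an edge between $\Delta$ and $\Delta'$ when $\Delta\prec\Delta'$ and no $\Delta''$ in $\mm$ satisfies $\Delta\prec\Delta''\prec\Delta'$. A \emph{proper colouring} assigns signs to the vertices so that adjacent vertices have opposite signs.

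\begin{theo}[Theorem \ref{regular}]\label{A}
If $\mm$ is regular, then $m(L(\mm))$ is at most the number of proper colourings of $\Gamma(\mm)$. In particular, if $\Gamma(\mm)$ contains a cycle of odd length, then no unitary group distinguishes $L(\mm)$.
\end{theo}

For example, take for $\rho$ the trivial character of $F^\times$. Then
\[ L([0,1]+[2,2]+[3,3]+[4,5]+[1,4]) \]
is a $\s$-invariant representation of $\GL_{10}(F)$ whose graph is a pentagon. It is a counterexample to Jacquet's conjecture for every extension $F/F_0$. The phenomenon is typical: among the $k!$ representations $L(\sum_j[j,k+w(j)])$ with $w\in\mathfrak S_k$, the proportion of distinguished ones tends to $0$ exponentially fast (Corollary \ref{counter}).

\subsection{}\label{introgeo}
We now state the general formula. Let $V=\bigoplus V_i$ be a graded complex vector space, where $\dim V_i$ is the multiplicity of $\rho\nu^i$ in the cuspidal support of $L(\mm)$. The group $\GG=\prod\GL(V_i)$ acts on the space $E$ of endomorphisms of $V$ of degree $1$. Its orbits $O_\nn$ are indexed by the multisegments $\nn$ with the same support as $\mm$. Let $\IC_\nn$ be the intersection complex of the closure of $O_\nn$.

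Let $\Theta$ be a set of representatives of the conjugacy classes of elements $\t\in\GG$ with $\t^2=1$. The space $E^\t$ of fixed points is a variety of Langlands parameters for $\GL_n(F_0)$, and the inclusion $\iota_\t:E^\t\to E$ is base change. For a $\GG$-equivariant complex $\mathcal F$ on $E$, set
\[ H_\t(\mathcal F)=H^*_{\GG^\t}(E^\t,\iota_\t^!\mathcal F). \]

\begin{theo}[Corollary \ref{formula}]\label{B}
For any multisegment $\mm$, one has
\[ m(L(\mm))=\sum_{\t\in\Theta}\dim\operatorname{Coker}\Big(\bigoplus_\nn\Ext^{>0}_\GG(\IC_\nn,\IC_\mm)\otimes H_\t(\IC_\nn)\to H_\t(\IC_\mm)\Big). \]
\end{theo}

More precisely, we describe the whole space of test functions on Hermitian matrices, completed at a cuspidal support, as a module over the Hecke algebra (Theorem \ref{comparison}).

\subsection{}
Let $\Lambda$ be the variety of pairs $(u,\xi)$ of commuting endomorphisms of $V$, of degrees $1$ and $-1$. It is the union of the conormal bundles of the orbits in $E$. Set
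\[ \Lambda_\t=\{(u,\xi)\in\Lambda\mid\t u=u\t,\ \t\xi=-\xi\t\}. \]
Let $c(\mm)$ be the number of pairs $(\t,Y)$, where $\t\in\Theta$ and $Y$ is an irreducible component of $\Lambda_\t$ whose generic point lies over $O_\mm$. Consider also the following condition on $\mm$.
\begin{itemize}
\item[$(*)$] For $(u,\xi)$ in a Zariski dense subset of the conormal bundle of $O_\mm$, the pairs $(u,\xi)$ and $(u,-\xi)$ are $\GG$-conjugate.
\end{itemize}
It holds whenever this bundle has an open $\GG$-orbit.

\begin{theo}[Theorems \ref{micro} and \ref{regular}]\label{C}
For any multisegment $\mm$, one has $m(L(\mm))\geq c(\mm)$. If $\mm$ satisfies $(*)$, then $L(\mm)$ is distinguished by a unitary group. If moreover $\mm$ is regular, then $m(L(\mm))=2^{e}$, where $e$ is the number of connected components of $\Gamma(\mm)$.
\end{theo}

By Lapid and M\'inguez \cite{LM}, a regular $\mm$ has the open orbit property if and only if $L(\mm)\times L(\mm)$ is irreducible. We thus get the exact multiplicity of all such representations.

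The formula of Theorem \ref{B} is cohomological, and we do not obtain a combinatorial criterion for arbitrary $\mm$. We do not know whether $m(L(\mm))\neq0$ implies $c(\mm)\neq0$.

\subsection{}
Let us explain the proof of Theorem \ref{B}. We compare two modules over a quiver Hecke algebra. The first comes from Hermitian matrices and the second from the functors $H_\t$. Both are filtered by signed involutions: the first by the geometric lemma, the second by the orbits of $\GG^\t$ on a flag variety. They agree in rank one, by a functional equation of \cite{FLO}. We record these properties as axioms in Section \ref{systems}. In Section \ref{comp} we prove that the axioms force a module to be reflexive. It is then determined in codimension one, so the two modules coincide.

The modules need not be projective, and the main point is to control their depth. Reduction to codimension one is in the spirit of Chang and Skjelbred \cite{CS}. That periods should be governed by the base change map between spaces of parameters is the philosophy of Prasad \cite{Pr} and of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. The closest earlier result we know of is Shtotland's description \cite{Sh} of the Iwahori invariant functions on $\GL_{2n}/\mathrm{Sp}_{2n}$ by equivariant $K$-theory.

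\subsection{}\label{intro2}
In Section \ref{two}, which is independent of the rest, we show that coefficients of characteristic $2$ behave in the opposite way.

\begin{theo}[Theorem \ref{chartwo}]\label{D}
Suppose that $p\neq2$. Let $\pi$ be an irreducible representation of $G$ over an algebraically closed field of characteristic $2$.
\begin{enumerate}
\item It is distinguished by $\GL_n(F_0)$ if and only if it is $\s$-selfdual.
\item If it is $\s$-invariant, it is distinguished by a quasi-split unitary group.
\end{enumerate}
\end{theo}

Assertion (1) is due to S\'echerre \cite[Theorem 10.8]{Se} for supercuspidal representations, and to Kurinczuk, Matringe and S\'echerre \cite{KMS} for cuspidal ones.

\section{Notation and basic definitions}

\subsection{Periods}
Write $G_n=\GL_n(F)$, and let $\omega$ be the quadratic character of $F_0^\times$ attached to $F$. Parabolic induction $\times$ and the Jacquet functors $r_{(n_1,\dots,n_t)}$ are normalized, and relative to upper triangular parabolic subgroups.

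Let $X_n$ be the space of invertible Hermitian matrices, with the action $g\cdot h=gh\,{}^t\s(g)$, and let $\Ss_n=C_c^\infty(X_n)$. For $\pi$ of finite length, set
\[ \Ee(\pi)=\Hom_{G_n}(\Ss_n,\pi)\simeq\bigoplus_{h\in G_n\backslash X_n}\Hom_{\mathrm U(h)}(\pi^\vee,1). \]
If $\pi$ is irreducible, then $\pi^\vee$ is the twist of $\pi$ by $g\mapsto{}^tg^{-1}$, and this automorphism permutes the unitary groups. Hence $\dim\Ee(\pi)=m(\pi)$.

Let $Q$ be the standard parabolic subgroup of type $(n_1,n_2)$ and $U$ its unipotent radical. The action map $U\times X_{n_1}\times X_{n_2}\to X_{n_1+n_2}$ is an open embedding. Given a function supported in its image, integrate it along $U$. Then multiply it by the power of the modulus character of $Q$ that makes this operation equivariant, and by the sign $\omega(\det h_2)^{n_1}$, where $h_2\in X_{n_2}$. This identifies the Jacquet module of the space of such functions with $\Ss_{n_1}\otimes\Ss_{n_2}$. We get embeddings
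\begin{equation}\label{prod}
\Ss_{n_1}\otimes\Ss_{n_2}\to r_{(n_1,n_2)}(\Ss_{n_1+n_2}),
\end{equation}
which are associative. The sign is the one imposed by the transfer factor of \cite{FLO}. By Frobenius reciprocity, we obtain associative and functorial maps
\begin{equation}\label{res}
\mathrm{res}:\Ee(\pi_1\times\pi_2)\to\Ee(\pi_1)\otimes\Ee(\pi_2).
\end{equation}

We will use the geometric lemma for $X_n$ in the following form. Let $\mathcal R_t$ denote $C_c^\infty(G_t)$, with $G_t\times G_t$ acting through $y\mapsto gy\,{}^t\s(g')$.

\begin{fact}[{\cite[Section 6]{FLO}, \cite[Section 4]{LR}}]\label{geom}\
\begin{enumerate}
\item The cokernel of \eqref{prod} has a filtration indexed by $1\leq t\leq\min(n_1,n_2)$. Its $t$-th quotient is induced from $\Ss_{n_1-t}\otimes\mathcal R_t\otimes\Ss_{n_2-t}$ along the lower triangular parabolic subgroup of $G_{n_1}\times G_{n_2}$ of type $(n_1-t,t),(t,n_2-t)$.
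\item The cuspidal part of $r_{(r,\dots,r)}(\Ss_{rd})$ has a filtration indexed by the involutions $w\in\mathfrak S_d$. The quotient attached to $w$ is the tensor product of a factor $\Ss_r$ for each fixed point and a factor $\mathcal R_r$ for each $2$-cycle. Given a decomposition of $\{1,\dots,d\}$ into intervals, the image of the corresponding iterate of \eqref{prod} accounts for exactly those $w$ which stabilize each interval.
\end{enumerate}
\end{fact}

By second adjointness, the groups $\Ext^*$ from the $t$-th quotient in (1) to $\pi_1\otimes\pi_2$ are
\begin{equation}\label{ext}
\Ext^*\big(\Ss_{n_1-t}\otimes\mathcal R_t\otimes\Ss_{n_2-t},\ r_{(n_1-t,t)}(\pi_1)\otimes r_{(t,n_2-t)}(\pi_2)\big).
\end{equation}
The action of the Bernstein centre shows that they vanish, unless these two Jacquet modules have irreducible subquotients $\pi_1'\otimes\kappa_1$ and $\kappa_2\otimes\pi_2'$ such that $\kappa_1^\s$ and $\kappa_2$ have the same cuspidal support.

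\subsection{Reduction to a line}
A \emph{line} is a set $\{\rho\nu^i\mid i\in\ZZ\}$ with $\rho$ cuspidal. An irreducible representation with $m(\pi)\neq0$ is $\s$-invariant \cite[Theorem 6.1]{FLO}. A $\s$-invariant irreducible representation can be written
\[ \pi=\pi_1\times\dots\times\pi_k\times\pi'\times\pi'^\s. \]
Here the $\pi_j$ are supported on distinct $\s$-invariant lines, and $\pi'$ is supported on a union $\Omega$ of lines with $\Omega\cap\Omega^\s=\emptyset$.

\begin{prop}\label{line}
One has $m(\pi)=m(\pi_1)\cdots m(\pi_k)$.
\end{prop}

\begin{proof}
The groups \eqref{ext} vanish when one splits off a factor $\pi_j$. Hence $\Ee(\pi)$ is the tensor product of the $\Ee(\pi_j)$ and of $\Ee(\pi'\times\pi'^\s)$. The functor $\Ee$ vanishes on representations of finite length and positive degree supported on $\Omega$. Thus only the last quotient of Fact \ref{geom}(1) contributes to $\Ee(\pi'\times\pi'^\s)$, and it contributes $\mathrm{End}(\pi')=\CC$.
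\end{proof}

\emph{Until the end of Section \ref{regsec}, we fix a $\s$-invariant cuspidal representation $\rho$ of $G_r$.}

Let $\delta([a,b])$ be the essentially square integrable representation whose cuspidal Jacquet module is $\rho\nu^b\otimes\dots\otimes\rho\nu^a$. An ordering $\mm=\Delta_1+\dots+\Delta_k$ is \emph{admissible} if $\Delta_j\prec\Delta_l$ implies $j<l$. For any such ordering, $L(\mm)$ is the unique irreducible subrepresentation of $\delta(\Delta_1)\times\dots\times\delta(\Delta_k)$. It is generic if and only if no two segments of $\mm$ are related by $\prec$ (see \cite{Ze}).

\subsection{The functional equation}
The representation $\rho$ is the base change of exactly two cuspidal representations $\rho^+$ and $\rho^-=\rho^+\omega$ of $\GL_r(F_0)$. Multiplication by a power of $|\det h|$ identifies $\Ee(\rho)$ with $\Ee(\rho\nu^z)$ for $z\in\CC$. For $(z_1,z_2)$ in general position, the map \eqref{res} is bijective for $\rho\nu^{z_1}\times\rho\nu^{z_2}$. Its inverse is given by the open periods of \cite{FLO}. After passing to contragredients, the results of that article give the following.

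\begin{fact}[{\cite[Theorems 6.1 and 12.4]{FLO}}]\label{FE}
The space $\Ee(\rho)$ has a basis $\alpha^+,\alpha^-$, attached to $\rho^+,\rho^-$, with the following property. Set $J^{\e,\e'}(z_1,z_2)=\mathrm{res}^{-1}(\alpha^\e\otimes\alpha^{\e'})$ and $z=z_1-z_2$. The standard intertwining operator takes $J^{\e,\e'}(z_1,z_2)$ to $C^{\e,\e'}(z)J^{\e',\e}(z_2,z_1)$ where, up to a nowhere vanishing entire function,
\[ C^{\e,\e'}(z)=\gamma(z,\rho^\e\times\rho^{\e'\vee})^{-1}\gamma(-z,\rho^{\e'}\times\rho^{\e\vee}\omega)^{-1}. \]
\end{fact}

The only property of $C^{\e,\e'}$ that we need is that it is regular at $z=1$, and vanishes there if and only if $\e=\e'$.

\section{Preliminaries on quiver Hecke algebras}

\subsection{The algebras}
A \emph{weight} is a finite sum $\beta=\sum\beta_i\alpha_i$ of symbols $\alpha_i$, $i\in\ZZ$, with non-negative integer coefficients. We identify it with the cuspidal support $\sum\beta_i[\rho\nu^i]$. Its degree is $d=\sum\beta_i$. A \emph{word} of weight $\beta$ is a sequence $\ii=(i_1,\dots,i_d)$ with $\sum\alpha_{i_k}=\beta$.

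Set $P=\CC[[x_1,\dots,x_d]]$, with fraction field $\KK$, and let $s_k$ be the transposition $(k,k+1)$. Let $A_\beta$ be the completed quiver Hecke algebra of type $\mathrm A_\infty$ and weight $\beta$ (\cite{KL,Ro}). It is generated by $P$, by orthogonal idempotents $e(\ii)$ commuting with $P$, and by elements $\psi_1,\dots,\psi_{d-1}$. It is finite over its centre $Z=(\bigoplus_\ii Pe(\ii))^{\mathfrak S_d}$, which is a power series ring.

The intertwining element $\tau_k$ equals $\psi_k$ on $e(\ii)$ if $i_k\neq i_{k+1}$, and $1+(x_k-x_{k+1})\psi_k$ otherwise. With the appropriate sign conventions, the $\tau_k$ satisfy the braid relations, the relation $\tau_kfe(\ii)=s_k(f)e(s_k\ii)\tau_k$ for $f\in P$, and
\begin{equation}\label{square}
\tau_k^2e(\ii)=\begin{cases}\pm(x_k-x_{k+1})e(\ii)&\text{if }|i_k-i_{k+1}|=1,\\ e(\ii)&\text{otherwise.}\end{cases}
\end{equation}
We write $\boxtimes$ for the completed tensor product over $\CC$. Concatenation of words gives a non-unital embedding of $A_{\beta'}\boxtimes A_{\beta''}$ in $A_{\beta'+\beta''}$.

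By Bushnell and Kutzko \cite{BuK}, the Bernstein block of $G_{rd}$ containing $\rho\times\dots\times\rho$ is equivalent to the category of modules over an affine Hecke algebra of $\GL_d$, compatibly with induction and Jacquet functors. By \cite{BrK,Ro}, the completion of this algebra at the central character $\beta$ is $A_\beta$, compatibly with parabolic subalgebras. We may therefore identify representations $\pi$ of finite length and cuspidal support $\beta$ with finite dimensional $A_\beta$-modules. The $P$-module $e(\ii)\pi$ corresponds to the part of $r_{(r,\dots,r)}(\pi)$ supported at $\rho\nu^{i_1}\otimes\dots\otimes\rho\nu^{i_d}$, the $x_k$ being local coordinates on the variety of unramified twists.

\subsection{Geometry}\label{geo}
Let $V,\GG,E$ be as in Paragraph \ref{introgeo}, with $\dim V_i=\beta_i$. Let $\Bb_\ii$ be the variety of flags $0=V^0\subset\dots\subset V^d=V$ of graded subspaces such that $V^k/V^{k-1}$ is a line in degree $i_k$. It is the product of the flag varieties of the $V_i$. Let $\widetilde E_\ii\subseteq E\times\Bb_\ii$ be the vector bundle of pairs $(u,V^\bullet)$ such that $u$ preserves $V^\bullet$, and let $f_\ii$ be its projection to $E$. By the decomposition theorem,
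\[ \bS=\bigoplus_\ii f_{\ii*}\CC[\dim\widetilde E_\ii]\simeq\bigoplus_\mm\IC_\mm\otimes L_\mm \]
for some graded vector spaces $L_\mm$. We need the following facts.
\begin{enumerate}
\item The algebra $A_\beta$ is the completion of $\Ext^*_\GG(\bS,\bS)$, and its simple modules are the $L_\mm$ (\cite{VV}). Up to signs, $x_k$ is the first Chern class of $V^k/V^{k-1}$ and $\psi_k$ acts as follows. If $i_k=i_{k+1}$, it is the push-pull operator along the $\mathbb P^1$-bundle which forgets $V^k$. Otherwise one of $\widetilde E_\ii$, $\widetilde E_{s_k\ii}$ is a subbundle of the other, and $\psi_k$ is the direct image or the Gysin restriction.
\item The fibres of the $f_\ii$ have no odd homology (see \cite{Ma}).
\item The module $L_\mm$ corresponds to $L(\mm)$. This is the usual geometric form of the Langlands classification \cite[Chapter 8]{CG}. The generic representation corresponds to the open orbit.
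\item The trace form identifies $T^*E$ with the pairs of endomorphisms of degrees $1$ and $-1$, and $\Lambda$ with the union of the conormal bundles of the orbits \cite{Lu}. Thus $\Lambda$ contains the singular support of each $\IC_\mm$.
\end{enumerate}

\section{The two Hermitian systems}\label{systems}

\subsection{The axioms}
For an involution $w\in\mathfrak S_d$, let $f(w)$ be its number of fixed points. Let $I_w$ be the prime ideal of $P$ generated by the $x_k-x_{w(k)}$.

\begin{defi}
A \emph{Hermitian system} is a family of finitely generated $A_\beta$-modules $N_\beta$, for $\beta\neq0$, with associative $A_{\beta'}\boxtimes A_{\beta''}$-linear products $N_{\beta'}\boxtimes N_{\beta''}\to N_{\beta'+\beta''}$, subject to the following conditions.
\begin{itemize}
\item[(H1)] The module $N_{\alpha_i}$ is free over $\CC[[x_1]]$, with a given basis $v_i^+,v_i^-$. For $\e\in\{\pm\}^d$, we write $v_\ii^\e\in e(\ii)N_\beta$ for the product of the $v_{i_k}^{\e_k}$.
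\item[(H2)] If $\ii$ is the concatenation of words $\ii^1,\dots,\ii^t$, then the product
\[ e(\ii^1)N\boxtimes\dots\boxtimes e(\ii^t)N\to e(\ii)N \]
is injective. Its cokernel has a finite filtration by $P$-modules with quotients $(P/I_w)^{\oplus2^{f(w)}}$, where $w$ ranges over the involutions which fix $\ii$ and do not stabilize each of the $t$ intervals.
\item[(H3)] In degree $2$ one has $\tau_1v_{(i,j)}^{(\e,\e')}=c\,v_{(j,i)}^{(\e',\e)}$ in $\KK\otimes_PN$, for some $c\in\KK$. If $i=j+1$, then $c\in P^\times$ when $\e=\e'$, and $c\in(x_1-x_2)P^\times$ when $\e\neq\e'$.
\end{itemize}
\end{defi}

\subsection{The $p$-adic system}
Project $\Ss_{rd}$ to the block of $\rho\times\dots\times\rho$, and let $M_\beta$ be the completion at $\beta$ of the corresponding module over the affine Hecke algebra. For $\pi$ of finite length and cuspidal support $\beta$, we have
\begin{equation}\label{rep}
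\Ee(\pi)=\Hom_{A_\beta}(M_\beta,\pi).
\end{equation}

\begin{prop}
With the products \eqref{prod}, the $M_\beta$ form a Hermitian system.
\end{prop}

\begin{proof}
For $d=1$, the Hecke algebra is a Laurent polynomial ring in one variable. The valuation of $\det h$ makes the module attached to $\Ss_r$ into a graded module, the variable having non-zero degree. This module is therefore free, of rank $\dim\Ee(\rho)=2$. Let $v_i^\pm$ be the basis dual to the two families $\alpha^\pm\in\Ee(\rho\nu^z)$, for $z$ near $i$. This gives (H1).

The part of $\mathcal R_r$ in the block of $\rho\otimes\rho$ is the ring of functions on the graph of $\rho\nu^z\mapsto(\rho\nu^z)^\s$, which is the diagonal. Thus Fact \ref{geom}(2) gives finite generation and (H2).

Under Frobenius reciprocity, the $J^{\e,\e'}$ are the coordinate forms of the $\KK$-basis $v_{(i,j)}^{(\e,\e')}$. The standard intertwining operator is given by $\tau_1$, up to an element of $\KK^\times$. The first assertion of (H3) thus follows from Fact \ref{FE}.

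Suppose that $i=j+1$. By (H2), the vectors $v$ form a $P$-basis of $M_{\alpha_i+\alpha_j}$. Hence $c\in P$, and the open periods are regular and non-zero at $(i,j)$ and $(j,i)$. By \eqref{square}, $c$ lies in $P^\times$ or in $(x_1-x_2)P^\times$. It is a unit if and only if the direct summand $Pv_{(i,j)}^{(\e,\e')}\oplus Pv_{(j,i)}^{(\e',\e)}$ is generated by its first vector. This means that the image of $J^{\e,\e'}(i,j)$ is the subrepresentation $\delta([j,i])$ of $\rho\nu^i\times\rho\nu^j$, which is the kernel of the intertwining operator. By Fact \ref{FE}, this happens if and only if $\e=\e'$.
\end{proof}

\subsection{The geometric system}
An element $\t\in\Theta$ is determined by the weight $\gamma\leq\beta$ of its $+1$-eigenspace. Let $\mathcal H_\beta$ be the completion of $\bigoplus_\t H_\t(\bS)$. It is an $A_\beta$-module. By base change, $e(\ii)H_\t(\bS)$ is the equivariant Borel--Moore homology $H_*^{\GG^\t}(Y_{\ii,\t})$ of
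\[ Y_{\ii,\t}=\{(u,V^\bullet)\in\widetilde E_\ii\mid\t u=u\t\}. \]
We omit completions from the notation.

\begin{prop}\label{geosys}
The $\mathcal H_\beta$ form a Hermitian system.
\end{prop}

\begin{proof}
In degree $1$ we have $\t=\pm1$, and we let $v_i^\pm$ be the two fundamental classes.

Recall the classification of the orbits of $\GL_a\times\GL_b$ on the flag variety of $\GL_{a+b}$ (see \cite{Ya}). For any $\t$ and any $V^\bullet\in\Bb_\ii$, there are an involution $w$ fixing $\ii$ and a homogeneous basis $y_1,\dots,y_d$ adapted to the flag, such that $\t y_k=y_{w(k)}$ if $w(k)\neq k$ and $\t y_k=\pm y_k$ otherwise. The pairs made of $\t\in\Theta$ and a $\GG^\t$-orbit in $\Bb_\ii$ are classified by $w$ and these $f(w)$ signs. The stabilizer of the flag is connected and solvable, with maximal torus $\{(t_k)\mid t_k=t_{w(k)}\}$.

The part of $Y_{\ii,\t}$ over such an orbit is a vector bundle. Its equivariant homology is therefore $P/I_w$, generated by the fundamental class, and it lies in even degrees. Hence the long exact sequences attached to unions of orbits break into short exact sequences.

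Write $\ii=\ii'\ii''$, with $\ii'$ of degree $d'$. The locus where $\t V^{d'}=V^{d'}$ is closed, and it is the union of the strata for which $w$ stabilizes $\{1,\dots,d'\}$. Passing to $V^{d'}$ and $V/V^{d'}$ maps the disjoint union over $\t$ of the quotient stacks of these loci onto
\[ \coprod_{\t',\t''}[Y_{\ii',\t'}/\GG'^{\t'}]\times[Y_{\ii'',\t''}/\GG''^{\t''}]. \]
This map is the quotient of a vector bundle by a vector group, so pull-back along it is bijective. We define the product to be this pull-back, followed by the direct image from the closed locus. It is associative. By base change, it commutes with the $x_k$ and with the $\psi_k$ for $k\neq d'$. The previous paragraph gives (H2) and finite generation. The $v_\ii^\e$ are the fundamental classes of the strata over closed orbits.

It remains to check (H3). It is clear when $|i-j|\geq2$. Suppose that $i=j+1$. Then $\widetilde E_{(i,j)}=E$ is a line, $\widetilde E_{(j,i)}$ is its origin, and $\tau_1$ is the Gysin restriction. If $\e=\e'$, then $E^\t=E$ and $c=\pm1$. Otherwise $E^\t=0$, and $c$ is the Euler class $\pm(x_1-x_2)$.

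Suppose that $i=j$, so that $Y_{\ii,\t}=\mathbb P^1$. If $\t$ is scalar, the homology has rank $1$ over $P$, and there is nothing to prove. Otherwise $\GG^\t$ is a torus, and the vectors $v$ are the classes of its two fixed points. The first Chern class of the $+1$-eigenline of $\t$ acts on them by $\pm x_1$ and $\pm x_2$, with the same sign, and it commutes with $\tau_1$. Hence $\tau_1$ exchanges the two $\KK$-lines.
\end{proof}

\section{The comparison theorem}\label{comp}

In this section we prove the following result.

\begin{theo}\label{comparison}
Let $N$ be a Hermitian system. For each $\beta$, there is an isomorphism of $A_\beta$-modules $N_\beta\simeq\mathcal H_\beta$ which preserves each line $Pv_\ii^\e$. In particular $M_\beta\simeq\mathcal H_\beta$.
\end{theo}

Let $N_\beta^0$ be the $A_\beta$-submodule generated by the $v_\ii^\e$. Recall that a finitely generated module over a regular domain is reflexive if and only if it is torsion-free and has depth at least $2$ at every prime of height at least $2$. It is then the intersection of its localizations at the primes of height $1$. Reflexivity is unaffected by restriction of scalars along a finite extension of regular local rings, such as $Z\subseteq P$.

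\subsection{Degree two}

\begin{lemm}\label{deg2}
In degree $2$, the module $N_\beta$ is free over $P$ and equal to $N^0_\beta$. The factor $c$ of {\rm(H3)} lies in $P$, and the ideal $cP$ does not depend on the system. If $i=j$ and $\e=\e'$, then $c\equiv1$ modulo $x_1-x_2$.
\end{lemm}

\begin{proof}
If $i\neq j$, the vectors $v$ form a basis by (H2), and the rest follows from (H3) and \eqref{square}.

Suppose that $i=j$, and set $y=x_1-x_2$. Let $N'\simeq P^4$ be the span of the four vectors $v$, so that $N_\beta/N'\simeq P/(y)$. As $yN_\beta\subseteq N'$, the operator $\tau_1=1+y\psi_1$ preserves $N'$. Since $\tau_1^2=1$, each factor $c$ is a unit. Modulo torsion, we have
\begin{equation}\label{demazure}
\psi_1v^{(+,-)}=y^{-1}\big(cv^{(-,+)}-v^{(+,-)}\big).
\end{equation}
Let $T$ be the torsion submodule of $N_\beta$. It embeds in $N_\beta/N'$. By \eqref{demazure}, the quotient $N_\beta/(N'+T)$ of the domain $P/(y)$ contains a copy of $P/(y)$. Hence $T=0$.

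Now $N_\beta/N'$ is a cyclic submodule of $y^{-1}N'/N'$ containing the class of \eqref{demazure}. This class has a unit coordinate, so it is a generator. Thus $v^{(+,+)}$, $v^{(-,-)}$, $v^{(+,-)}$ and $\psi_1v^{(+,-)}$ form a basis of $N_\beta$. Finally $\psi_1v^{(\e,\e)}=y^{-1}(c-1)v^{(\e,\e)}$ belongs to $N_\beta$, so $y$ divides $c-1$.
\end{proof}

\subsection{Localization}
Fix a word $\ii$ and a prime ideal $\pp$ of $P$. Join $k$ and $l$ when $|i_k-i_l|\leq1$ and $x_k-x_l\in\pp$. We call the connected components of the resulting graph on $\{1,\dots,d\}$ the \emph{clusters}. Let $\ii^1,\dots,\ii^t$ be the corresponding subwords.

\begin{lemm}\label{loc}
Up to a permutation of the variables, $(e(\ii)N)_\pp$ is isomorphic to the localization of $e(\ii^1)N\boxtimes\dots\boxtimes e(\ii^t)N$. If all clusters have at most two elements, it is free and equal to $(e(\ii)N^0)_\pp$.
\end{lemm}

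\begin{proof}
If $k$ and $k+1$ lie in different clusters, then \eqref{square} shows that $\tau_k$ is a semilinear bijection from $(e(\ii)N)_\pp$ to $(e(s_k\ii)N)_{s_k\pp}$. The same holds for $N^0$. We may thus assume that the clusters are intervals.

An involution $w$ which fixes $\ii$ and does not stabilize each cluster satisfies $I_w\not\subseteq\pp$. Hence the cokernel in (H2) vanishes at $\pp$. The last assertion follows from Lemma \ref{deg2}, since products of elements of $N^0$ lie in $N^0$.
\end{proof}

\begin{coro}\label{sandwich}
The module $N_\beta$ is torsion-free over $P$, and the $v_\ii^\e$ form a basis of $\KK\otimes_PN_\beta$. One has $N^0_\beta\subseteq N_\beta\subseteq N^1_\beta$, where $N^1_\beta$ is the intersection of the localizations of $N^0_\beta$ at the primes of height $1$.
\end{coro}

\begin{proof}
Apply (H2) with $t=d$. The $v_\ii^\e$ span a free module with torsion quotient, and any associated prime of $e(\ii)N_\beta$ is an $I_w$ with $w$ fixing $\ii$. The clusters of $I_w$ are the orbits of $w$. By Lemma \ref{loc}, the localization at $I_w$ is free, so $I_w$ is not associated unless it is zero. Finally, the clusters of a prime of height $1$ have at most two elements, so $N_\beta$ and $N^0_\beta$ agree there.
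\end{proof}

\begin{lemm}\label{generic}
Let $N$ and $N'$ be two Hermitian systems. There is an isomorphism of $A_\beta$-modules $\KK\otimes_PN'_\beta\simeq\KK\otimes_PN_\beta$ which preserves the lines $Pv_\ii^\e$. It identifies $N'^0_\beta$ with $N^0_\beta$, and $N'^1_\beta$ with $N^1_\beta$.
\end{lemm}

\begin{proof}
Write $b=(\ii,\e)$. By associativity, we have $\tau_kv_b=c_k(b)v_{s_kb}$ and $\tau_kv'_b=c'_k(b)v'_{s_kb}$, where the factors are those of (H3) in the variables $x_k,x_{k+1}$. By Lemma \ref{deg2}, the ratio $c_k(b)/c'_k(b)$ is a unit, and its constant term is $1$ if $s_kb=b$. On the free $P$-module with basis the symbols $[b]$, define
\[ T_k(f[b])=s_k(f)\,\frac{c_k(b)}{c'_k(b)}\,[s_kb]. \]
The braid relations and \eqref{square} hold in both systems. Hence the $T_k$ define a semilinear action of $\mathfrak S_d$.

In each orbit, choose $b$ so that equal pairs $(i_k,\e_k)$ occupy consecutive positions. Its stabilizer is generated by simple transpositions, so it acts trivially on $P[b]$ modulo the maximal ideal. The average of $[b]$ over the stabilizer is thus an invariant generator of $P[b]$. Translating it, we obtain units $f_b$, for all $b$, such that $T_k(f_b[b])=f_{s_kb}[s_kb]$.

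The $\KK$-linear map $v'_b\mapsto f_bv_b$ then commutes with the $e(\ii)$ and the $\tau_k$, hence with $A_\beta$.
\end{proof}

\subsection{Small weights}
Say that $\beta$ is \emph{small} if it is a multiple of some $\alpha_i$, or if $\beta\leq2\alpha_i+2\alpha_{i+1}$ for some $i$.

\begin{lemm}\label{small}
If $\beta$ is small, then $\mathcal H_\beta$ is reflexive and equal to $\mathcal H_\beta^0$.
\end{lemm}

\begin{proof}
It suffices to prove that $e(\ii)\mathcal H_\beta$ is reflexive and contained in $\mathcal H^0_\beta$, for $\ii$ in a set of words such that each $\IC_\mm$ occurs in one of the $f_{\ii*}\CC$. Indeed, each $H_\t(\IC_\mm)$ is then a direct summand of a reflexive $Z$-module, and these $e(\ii)$ generate $A_\beta$ as a two-sided ideal.

The increasing word accounts for the zero orbit, and the decreasing word for the open orbit. The only other orbit is that of the maps of rank $1$ when $\beta=2\alpha_i+2\alpha_{i+1}$. Its closure is the image of $f_\ii$ for $\ii=(i,i+1,i+1,i)$.

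Fix $\t$, and let $R$ be the completion of $H^*_{\GG^\t}(\mathrm{pt})$. It is a power series ring, finite and free over $Z$. For the first two words, $Y_{\ii,\t}$ is $\Bb_\ii$ or $E^\t\times\Bb_\ii$. Its homology is $P\otimes_ZR$, which is free. Equal letters being adjacent, the $\psi_k$ provide the push-pull operators of all simple roots of $\GG$. The class of any $\GG^\t$-orbit closure in $\Bb_\ii$ is obtained from that of a closed orbit by such operators, up to a non-zero scalar \cite{RS}. This settles these two words.

Now let $\ii=(i,i+1,i+1,i)$. Then $Y_{\ii,\t}=Y\times\mathbb P(V_{i+1})$, where
\[ Y=\{(u,D)\in E^\t\times\mathbb P(V_i)\mid u(D)=0\}. \]
If $\t$ is scalar on $V_i$, then $Y$ is a vector bundle over the single orbit $\mathbb P(V_i)$, and the previous argument applies with the operator $\psi_2$.

Otherwise, let $D_\pm$ be the eigenlines of $\t$ in $V_i$, with first Chern classes $t_\pm$. A map in $E^\t$ which kills any other line is zero. Thus $Y$ is the union of the curve $C=\{0\}\times\mathbb P(V_i)$ and of the two disjoint vector spaces
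\[ Y_\pm=\Hom(D_\mp,V_{i+1}^\mp)\times\{D_\pm\}, \]
where $V_{i+1}^\pm$ are the eigenspaces of $\t$ in $V_{i+1}$. Let $e_\pm\in R$ be the Euler class of $Y_\pm$. There is an exact sequence
\[ 0\to R[Y_+]\oplus R[Y_-]\to H_*^{\GG^\t}(Y)\to R/(t_+-t_-)\to0. \]
Hence $H_*^{\GG^\t}(Y)$ is generated by $[C]$, $[Y_+]$ and $[Y_-]$, with the single relation
\[ (t_+-t_-)[C]=\pm\big(e_+[Y_+]-e_-[Y_-]\big). \]
If $\t$ is scalar on $V_{i+1}$, then one of $e_+,e_-$ is $1$ and this module is free. If not, then $t_+-t_-$, $e_+$ and $e_-$ are independent linear forms. The Koszul complex then exhibits the module as the kernel of a map $R^3\to R$, so it is reflexive. By the projective bundle formula, $H_*^{\GG^\t}(Y_{\ii,\t})$ is a sum of two copies of it, and is reflexive too.

This homology is also the sum of the images of the homologies of $C\times\mathbb P(V_{i+1})$ and of the $Y_\pm\times\mathbb P(V_{i+1})$. The first image comes from the increasing word, through $\psi_3\psi_2$. The other two are generated by vectors $v$ under $P$ and $\psi_2$. Hence all three lie in $\mathcal H^0_\beta$.
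\end{proof}

\subsection{Proof of Theorem \ref{comparison}}
If $\beta$ is small, Lemma \ref{small} gives $\mathcal H^0_\beta=\mathcal H^1_\beta$. By Lemma \ref{generic} and Corollary \ref{sandwich}, it follows that $N_\beta\simeq\mathcal H_\beta$. In particular $N_\beta$ is reflexive for small $\beta$.

We claim that $N_\beta$ is reflexive for all $\beta$. It is torsion-free. Fix a word $\ii$ and a prime $\pp$ of height at least $2$. By (H2), the module $e(\ii)N_\beta$ is filtered by copies of the regular rings $P/I_w$, where $w$ fixes $\ii$ and may be trivial. If $\pp/I_w$ has height at least $2$ for each such $w$ with $I_w\subseteq\pp$, then the depth at $\pp$ is at least $2$.

Otherwise there is such a $w$ for which $\pp/I_w$ has height at most $1$. The ring $P/I_w$ has one variable for each orbit of $w$, and $\pp/I_w$ contains the difference of at most one pair of these variables. Hence the clusters are the orbits of $w$, except that two of them may be merged. Each orbit has weight $\alpha_j$ or $2\alpha_j$, so a merged cluster has small weight. By Lemmas \ref{loc} and \ref{deg2}, $(e(\ii)N_\beta)_\pp$ is a localization of a product of free modules and of at most one reflexive module. It is therefore reflexive, and has depth at least $2$. This proves the claim.

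Thus $N_\beta=N^1_\beta$ for every Hermitian system, including $\mathcal H$. Lemma \ref{generic} concludes the proof. \qed

\subsection{First consequences}

\begin{coro}\label{formula}
The space $\Ee(L(\mm))$ is dual to the direct sum, over $\t\in\Theta$, of the cokernels of the maps
\begin{equation}\label{coker}
\bigoplus_\nn\Ext^{>0}_\GG(\IC_\nn,\IC_\mm)\otimes H_\t(\IC_\nn)\to H_\t(\IC_\mm).
\end{equation}
\end{coro}

\begin{proof}
By \eqref{rep} and Theorem \ref{comparison}, we have $\Ee(L(\mm))=\bigoplus_\t\Hom(H_\t(\bS),L_\mm)$. The algebra $\Ext_\GG^*(\bS,\bS)$ is Morita equivalent to $\bigoplus_{\nn,\nn'}\Ext_\GG^*(\IC_\nn,\IC_{\nn'})$. The latter is non-negatively graded, and its part of degree $0$ is spanned by the identities of the $\IC_\nn$. The equivalence takes $H_\t(\bS)$ to $\bigoplus_\nn H_\t(\IC_\nn)$, and $L_\mm$ to the one-dimensional module at $\mm$ on which elements of positive degree act by zero.
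\end{proof}

\begin{coro}\label{grading}
For $\pi$ of finite length and cuspidal support $\beta$, there is a functorial decomposition $\Ee(\pi)=\bigoplus_{\gamma\leq\beta}\Ee(\pi)_\gamma$ with the following properties.
\begin{enumerate}
\item The map \eqref{res} preserves the total weight $\gamma$.
\item If $\pi$ is irreducible, then $\Ee(\pi)_0$ and $\Ee(\pi)_\beta$ have dimension $1$ when $\pi$ is generic, and are zero otherwise.
\item If $\pi=\delta(\Delta)$, then $\Ee(\pi)_\gamma=0$ for $\gamma\neq0,\beta$.
\end{enumerate}
\end{coro}

\begin{proof}
The decomposition of $\mathcal H_\beta$ according to $\t$ gives $M_\beta=\bigoplus_\gamma M_{\beta,\gamma}$. Here $M_{\beta,\gamma}$ is the intersection of $M_\beta$ with the $\KK$-span of the $v_\ii^\e$ such that $\sum_{\e_k=+}\alpha_{i_k}=\gamma$. This description shows that the products of the system $M$ are graded, which gives (1).

For $\t=\pm1$, the module $H_\t(\bS)=\Ext_\GG^*(\CC_E,\bS)$ is the projective cover of the simple module attached to the open orbit. This gives (2).

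The module $\delta([a,b])$ is concentrated on the word $\ii=(b,\dots,a)$. By (H2), $e(\ii)M_\beta$ is spanned by the $v_\ii^\e$. If $\e_k\neq\e_{k+1}$, then (H3) and \eqref{square} show that $v_\ii^\e$ is a unit times $\tau_kv_{s_k\ii}^{s_k\e}$. It is thus killed by every homomorphism to $\delta([a,b])$. This gives (3).
\end{proof}

\section{The microlocal criterion}

\subsection{}
Let $W$ be a subspace of $E$, with inclusion $\iota$ and conormal bundle $T_W^*E$. We use three properties of Sato's microlocalization functor $\mu_W$ (\cite[Theorem 4.3.2, Corollary 5.4.10, Proposition 10.3.19]{KS}).
\begin{enumerate}
\item There is a functorial isomorphism $H^*(W,\iota^!\mathcal F)\simeq H^*(T^*_WE,\mu_W\mathcal F)$, compatible with restriction to open subsets of $W$.
\item The support of $\mu_W\mathcal F$ is contained in the singular support of $\mathcal F$.
\item Up to a shift which depends only on $W$, the functor $\mu_W$ takes perverse sheaves to perverse sheaves.
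\end{enumerate}

\begin{theo}\label{micro}
For any $\mm$, one has $m(L(\mm))\geq c(\mm)$. If $\mm$ satisfies $(*)$, then $c(\mm)\geq1$.
\end{theo}

\subsection{Proof of the inequality}
Fix $\t$ and set $W=E^\t$, so that $\Lambda_\t=\Lambda\cap T_W^*E$. The connected group $\GG^\t$ has finitely many orbits $\Oo$ in $W$. The part $\Lambda_\Oo$ of $\Lambda_\t$ over $\Oo$ is a vector bundle. Each irreducible component of $\Lambda_\t$ is thus the closure of a unique $\Lambda_\Oo$. The orbits contained in $O_\mm$ are the connected components of the smooth variety $O_\mm^\t$. They correspond to the decompositions $\mm=\mm^++\mm^-$ in which $\mm^+$ has the weight of the $+1$-eigenspace of $\t$.

For $\Oo\subseteq O_\mm$, the stalk of $\iota^!\IC_\mm$ at a point of $\Oo$ has dimension $1$. Restriction to this stalk gives a linear form $\lambda_\Oo$ on $H_\t(\IC_\mm)$, well defined up to a scalar.

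\begin{lemm}\label{indep}
The forms $\lambda_\Oo$ are linearly independent.
\end{lemm}

\begin{proof}
The stabilizers in $\GG^\t$ of the points of $W$ are connected, and the fibres of $f_\ii$ have no odd homology. Hence the part of $Y_{\ii,\t}$ over any orbit has no odd equivariant homology. It follows that restriction from $H_\t(\bS)$ to any open $\GG^\t$-stable subset of $W$ is surjective. The same is then true for the direct summand $\IC_\mm$.

Apply this to the complement of the boundary of $O_\mm$. We find that $H_\t(\IC_\mm)$ surjects onto $\bigoplus_{\Oo\subseteq O_\mm}H^*_{\GG^\t}(\Oo)$, up to shifts. The form $\lambda_\Oo$ is the projection to $H^0_{\GG^\t}(\Oo)$.
\end{proof}

\begin{lemm}\label{kill}
Let $\Oo\subseteq O_\mm$, and suppose that the closure of $\Lambda_\Oo$ is an irreducible component of $\Lambda_\t$. Then $\lambda_\Oo$ vanishes on the image of \eqref{coker}.
\end{lemm}

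\begin{proof}
The finitely many complexes $\mu_W\IC_\nn$ are supported on $\Lambda_\t$, and are perverse up to a common shift. Choose a general point $\zeta=(u,\xi)$ of $\Lambda_\Oo$. By assumption, $\Lambda_\t$ coincides with the manifold $\Lambda_\Oo$ near $\zeta$, and all these complexes have locally constant cohomology on it near $\zeta$. Their stalks at $\zeta$ are therefore concentrated in a single degree, \emph{which does not depend on $\nn$}. Consequently, a morphism $\IC_\nn\to\IC_\mm[j]$ with $j>0$ induces zero on these stalks. Property (1) gives a functorial map
\[ H_\t(\mathcal F)\to H^*(T^*_WE,\mu_W\mathcal F)\to H^*(\mu_W\mathcal F)_\zeta. \]
For $\mathcal F=\IC_\mm$, this map thus vanishes on the image of \eqref{coker}.

It remains to identify it with $\lambda_\Oo$. Near $u$, the complex $\IC_\mm$ is a shift of the constant sheaf on the $\t$-stable submanifold $O_\mm$. There are local analytic coordinates in which $\t$ is linear and $O_\mm$ is a subspace. The Fourier--Sato transform of the constant sheaf on a subspace is a shift of the constant sheaf on its annihilator. Hence, over a neighbourhood of $u$, the complex $\mu_W\IC_\mm$ is a shift of the constant sheaf on the vector bundle $\Lambda_\Oo$. The map from $(\iota^!\IC_\mm)_u$ to its stalk at $\zeta$ is therefore an isomorphism.
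\end{proof}

Lemmas \ref{indep} and \ref{kill}, with Corollary \ref{formula}, give $m(L(\mm))\geq c(\mm)$.

\subsection{End of the proof of Theorem \ref{micro}}\label{star}
Suppose that $(*)$ holds. Choose a point $(u,\xi)$ of the conormal bundle of $O_\mm$ which lies in the closure of no other conormal bundle, and an element $g\in\GG$ conjugating it to $(u,-\xi)$. Then $g^2$ commutes with $u$ and $\xi$. Let $y$ be a square root of $g^2$ which is a polynomial in $g^2$. The element $\t=gy^{-1}$ of $\GG$ satisfies $\t^2=1$, and $(u,\xi)\in\Lambda_\t$.

Let $Y$ be an irreducible component of $\Lambda_\t$ through $(u,\xi)$. It lies in the closure of one conormal bundle, which must be that of $O_\mm$. Since $O_\mm$ is open in its closure, the generic point of $Y$ lies over $O_\mm$, and more precisely over the $\GG^\t$-orbit of $u$. Thus $c(\mm)\geq1$. \qed

\section{The regular case}\label{regsec}

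\subsection{The colouring theorem}
Let $\mm$ be a regular multisegment.

\begin{lemm}\label{inj}
For any admissible ordering $\mm=\Delta_1+\dots+\Delta_k$, the map
\[ \mathrm{res}:\Ee(\delta(\Delta_1)\times\dots\times\delta(\Delta_k))\to\Ee(\delta(\Delta_1))\otimes\dots\otimes\Ee(\delta(\Delta_k)) \]
is injective.
\end{lemm}

\begin{proof}
Write $\Delta_j=[a_j,b_j]$. By induction, it suffices to prove that the groups \eqref{ext} vanish for $\pi_1=\delta(\Delta_1)$ and $\pi_2=\delta(\Delta_2)\times\dots\times\delta(\Delta_k)$. If they do not, then some non-empty subsegment $[a_1,c]$ of $\Delta_1$ is a disjoint union of subsegments $[c_j,b_j]$ of some of the $\Delta_j$, with $j\geq2$. The one containing $a_1$ gives $a_j\leq a_1\leq b_j\leq b_1$. By regularity we get $\Delta_j\prec\Delta_1$, which contradicts admissibility.
\end{proof}

\begin{theo}\label{regular}
The multiplicity $m(L(\mm))$ is at most the number of proper colourings of $\Gamma(\mm)$. If $\mm$ satisfies $(*)$, both numbers equal $2^e$, where $e$ is the number of connected components of $\Gamma(\mm)$.
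\end{theo}

\begin{proof}
Suppose that $\Ee(L(\mm))_\gamma\neq0$. For any admissible ordering, Lemma \ref{inj} and Corollary \ref{grading}(1) embed this space in the part of weight $\gamma$ of $\bigotimes_j\Ee(\delta(\Delta_j))$. By Corollary \ref{grading}(2) and (3), this tensor product is a sum of lines indexed by the subsets $\mm^+$ of $\mm$. The weight of the line indexed by $\mm^+$ is the weight of $\mm^+$.

The segments have distinct beginnings, so their weights are linearly independent. Hence $\gamma$ is the weight of a unique subset $\mm^+$, which does not depend on the ordering, and $\Ee(L(\mm))_\gamma$ has dimension $1$. Give the sign $+$ to the segments of $\mm^+$ and the sign $-$ to the others. We claim that this colouring is proper.

Let $\Delta\prec\Delta'$ be an edge of $\Gamma(\mm)$. A segment $\Delta''$ whose beginning and end lie strictly between those of $\Delta$ and $\Delta'$ would satisfy $\Delta\prec\Delta''\prec\Delta'$. Hence $\Delta'$ covers $\Delta$ in the partial order generated by $\prec$, and there is an admissible ordering in which they are consecutive. The corresponding induced representation contains a subrepresentation of the form $\pi'\times L(\Delta+\Delta')\times\pi''$, which must contain $L(\mm)$. The embedding of $\Ee(L(\mm))_\gamma$ therefore factors through
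\[ \Ee(\pi')\otimes\Ee(L(\Delta+\Delta'))\otimes\Ee(\pi''). \]
The representation $L(\Delta+\Delta')$ is not generic. By Corollary \ref{grading}(2), the middle factor has no component in which $\Delta$ and $\Delta'$ have the same sign. This proves the claim, and the inequality.

Now suppose that $(*)$ holds, and let $u,\xi,\t$ be as in Paragraph \ref{star}. Write $V=\bigoplus_{\Delta\in\mm}V_\Delta$, where $V_\Delta$ is a Jordan block of $u$ contained in an eigenspace of $\t$. A non-zero map $V_{\Delta'}\to V_\Delta$ of degree $-1$ commuting with $u$ exists only if $\Delta\prec\Delta'$. In that case $\Delta$ and $\Delta'$ lie in the same connected component of $\Gamma(\mm)$. Thus $\xi$ preserves the sum of the $V_\Delta$ over each connected component, and we may change the sign of $\t$ on any of these sums.

We obtain $2^e$ involutions, with distinct decompositions $\mm=\mm^++\mm^-$. By Paragraph \ref{star}, each of them contributes to $c(\mm)$. Hence $m(L(\mm))\geq2^e$ by Theorem \ref{micro}. Since there are at most $2^e$ proper colourings, the theorem follows.
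\end{proof}

\subsection{Counterexamples to Jacquet's conjecture}
For $k\geq4$, consider the regular multisegment
\[ \mm_k=[0,1]+[2,2]+\dots+[k-2,k-2]+[k-1,k]+[1,k-1], \]
of degree $2k$. Multisegments of this kind occur in the study of reducible squares \cite{LM}, the case $k=4$ going back to Leclerc \cite{Le}. For $w\in\mathfrak S_k$, set $\mm_w=\sum_{j=1}^k[j,k+w(j)]$.

\begin{coro}\label{counter}\
\begin{enumerate}
\item One has $m(L(\mm_k))=2$ if $k$ is even, and $m(L(\mm_k))=0$ if $k$ is odd.
\item For every $n\geq10$, the group $\GL_n(F)$ has a $\s$-invariant irreducible representation which is distinguished by no unitary group.
\item The proportion of $w\in\mathfrak S_k$ such that $m(L(\mm_w))\neq0$ is at most $(119/120)^{\lfloor k/5\rfloor}$.
\end{enumerate}
\end{coro}

\begin{proof}
The only relations in $\mm_k$ are those between consecutive terms of the two chains
\[ [0,1]\prec[2,2]\prec\dots\prec[k-2,k-2]\prec[k-1,k],\qquad[0,1]\prec[1,k-1]\prec[k-1,k]. \]
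Thus $\Gamma(\mm_k)$ is a cycle of length $k$. If $k$ is odd, it has no proper colouring. If $k$ is even, a proper colouring defines an involution $\t$ which fixes $u$ and anticommutes with every conormal vector $\xi$ at $u$, so $(*)$ holds. This gives (1).

For (2), take for $\rho$ the trivial character of $F^\times$, and add to $\mm_5$ the segments $[10j,10j]$ for $1\leq j\leq n-10$.

For (3), suppose that the values of $w$ at five consecutive positions are in the same relative order as $1,3,4,2,5$. The five corresponding segments then form a cycle of length $5$ in $\Gamma(\mm_w)$. For $\lfloor k/5\rfloor$ disjoint blocks of positions, these events are independent, and each has probability $1/120$.
\end{proof}

\section{The case of characteristic $2$}\label{two}

In this section, $F/F_0$ is a quadratic extension of non-Archimedean local fields of any characteristic, with $p\neq2$. Representations have coefficients in an algebraically closed field of characteristic $2$. Let $\mathfrak o$ be the ring of integers of $F$ and $\pp_F$ its maximal ideal, and set $K_j=1+\mathrm M_n(\pp_F^j)$.

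\subsection{A lemma on bilinear forms}
The idea of the next lemma is classical for finite groups, where it underlies Fong's lemma on selfdual modules in characteristic $2$.

\begin{lemm}\label{fong}
Let $\vartheta$ be a continuous involution of $G_n$, and let $\pi$ be an irreducible representation with $\pi\circ\vartheta\simeq\pi^\vee$. Suppose that some $\vartheta$-stable open pro-$p$-subgroup $K$ has a character $\chi$ which occurs in $\pi$ with multiplicity $1$ and satisfies $\chi\circ\vartheta=\chi^{-1}$. Then $\pi$ is distinguished by $G_n^\vartheta$.
\end{lemm}

\begin{proof}
There is a non-degenerate bilinear form $B$ on $\pi$ such that $B(gv,\vartheta(g)v')=B(v,v')$, and it is unique up to a scalar. Its transpose is therefore $cB$ with $c^2=1$, so $B$ is symmetric. It follows that $v\mapsto B(v,v)^{1/2}$ is a \emph{linear} form. It is invariant under $G_n^\vartheta$.

The restriction of $\pi$ to $K$ is semisimple, and the $\chi$-eigenline is orthogonal to all the other isotypic components. Hence $B$ does not vanish on this line, and the linear form is non-zero.
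\end{proof}

\subsection{Characters of multiplicity one}
For a partition $\mu$ of $n$, let $\pi_\mu$ be the space of locally constant functions on the variety of flags of type $\mu$ in $F^n$. Let $\pi$ be irreducible. By Henniart and Vign\'eras \cite[Theorems 1.3 and 1.6]{HV}, there are integers $c_\pi(\mu)$ such that $\pi$ and $\sum c_\pi(\mu)\pi_\mu$ have the same restriction to $K_j$ for large $j$. Moreover, the minimal elements of the support of $c_\pi$ for the dominance order correspond to the extremal degenerate Whittaker models of $\pi$, and the value of $c_\pi$ there is the multiplicity of the model. By Vign\'eras \cite[V.5]{Vi}, there is such a model with multiplicity $1$.

We may thus fix a minimal element $\lambda$ of the support with $c_\pi(\lambda)=1$. Let $A$ be a nilpotent Jordan matrix with $\dim\ker A^i=\lambda_1+\dots+\lambda_i$ for all $i$. The following characters go back to Howe (see \cite{HV}).

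\begin{lemm}\label{howe}
Let $j$ be large and let $j<l\leq2j$. Let $\psi$ be a character of $F$ which is trivial on $\pp_F^l$ but not on $\pp_F^{l-1}$. Then the character $\chi(1+x)=\psi(\mathrm{tr}(Ax))$ of $K_j$ occurs in $\pi$ with multiplicity $1$.
\end{lemm}

\begin{proof}
The $K_j$-orbits on flags of type $\mu$ correspond to the flags of direct summands of type $\mu$ in $(\mathfrak o/\pp_F^j)^n$. By Mackey's formula, the multiplicity of $\chi$ in $\pi_\mu$ is the number of those flags for which $A$ maps each term into the previous one modulo $\pp_F^{l-j}$. For such a flag, the $i$-th term lies in $\ker A^i$ modulo $\pp_F^{l-j}$. Hence the multiplicity is zero unless $\mu\leq\lambda$, and for $\mu=\lambda$ the flag is determined modulo $\pp_F^{l-j}$.

By minimality of $\lambda$, the multiplicity of $\chi$ in $\pi$ is thus the number of lifts modulo $\pp_F^j$ of one flag modulo $\pp_F^{l-j}$. This is $1$ if $l=2j$. For $l<2j$ it is a power of $p$, and the assertion is to be read in the coefficient field: \emph{the multiplicity is odd}.
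\end{proof}

Odd multiplicity is all that Lemma \ref{fong} requires. Indeed, its proof shows that $B$ is non-degenerate on the $\chi$-isotypic component, and a non-degenerate form on a space of odd dimension is not alternating.

\subsection{The distinction theorem}

\begin{theo}\label{chartwo}
Let $\pi$ be an irreducible representation of $G_n$.
\begin{enumerate}
\item It is distinguished by $\GL_n(F_0)$ if and only if it is $\s$-selfdual.
\item If it is $\s$-invariant, it is distinguished by a quasi-split unitary group.
\end{enumerate}
\end{theo}

\begin{proof}
Fix a large $j$. For either sign, there is a non-trivial character $\psi$ of $F$ with $\psi\circ\s=\psi^{\pm1}$. After scaling it by an element of $F_0^\times$, we may assume that it is as in Lemma \ref{howe}, with $l\in\{2j-1,2j\}$. The character $\chi$ then has odd multiplicity in $\pi$.

In (1), necessity is \cite[Theorem 4.1]{Se}. Conversely, choose $\psi$ with $\psi\circ\s=\psi^{-1}$. Since $\s(A)=A$, we have $\chi\circ\s=\chi^{-1}$, and Lemma \ref{fong} applies with $\vartheta=\s$.

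For (2), let $h$ be block diagonal, with the same block sizes as $A$, each block being plus or minus the antidiagonal permutation matrix. Let the signs alternate on the blocks of odd size, so that the Hermitian form $h$ has maximal Witt index. Set $x^*=h\,{}^t\s(x)h^{-1}$ and $\vartheta(g)=(g^*)^{-1}$. Then $A^*=A$, the group $K_j$ is $\vartheta$-stable, and $\vartheta(1+x)\equiv1-x^*$ modulo $\pp_F^{2j}$. Choosing $\psi$ with $\psi\circ\s=\psi$, we get $\chi\circ\vartheta=\chi^{-1}$. By the modular version of the theorem of Gelfand and Kazhdan \cite[Proposition 8.4]{SV}, we have $\pi\circ\vartheta\simeq\pi^{\s\vee}\simeq\pi^\vee$. Lemma \ref{fong} applies again.
\end{proof}

\end{document}
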